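\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb{Z}}\def\N{\mathbb{N}}\def\R{\mathbb{R}}\def\T{\mathbb{T}}
\def\E{\mathbb{E}}\def\Pr{\mathbb{P}}
\def\eps{\varepsilon}\def\D{\Delta}
\def\LL{\mathcal{L}}\def\FF{\mathcal{F}}\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}\def\PP{\mathcal{P}}\def\RR{\mathcal{R}}
\def\sfr{\mathsf{sf}}\def\ex{\mathrm{ex}}

\title{A square--root upper bound for sum--free subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s showed that every set of $N$ positive integers has a sum--free subset of size at least $N/3$. We construct sets of $N$ positive integers in which every sum--free subset has at most $N/3+N^{1/2+o(1)}$ elements. No construction by independent random sampling can have a smaller exponent. The proof combines a linear stability theorem for sparse random sets with long chains $a,2a,4a,\dots$
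\end{abstract}

\section{Introduction}

A set is {\it sum--free} if it has no solution to $a+b=c$, where $a=b$ is allowed. For a finite $A\subset\N$ let $\sfr(A)$ be the largest size of a sum--free subset of $A$, and put
$$\psi(A)=\sfr(A)-|A|/3\,,\qquad \psi(N)=\min_{|A|=N}\psi(A)\,.$$
The sets $B_x=\{a\in\Z:\|ax\|>1/3\}$ are sum--free. By averaging over $x$, Erd\H{o}s \cite{Erdos} obtained $\psi(N)\ge0$. Alon and Kleitman \cite{AK} and Bourgain \cite{Bourgain} improved this by constants, and Schoen and Shkredov \cite{SS} studied subsets of $\mathbb F_p$ with small excess. Bedert \cite{Bedert} proved that $\psi(N)\gg\log\log N$.

In the other direction, Eberhard, Green and Manners \cite{EGM} showed that $\psi(N)=o(N)$, see also \cite{Eberhard}, and Zhang \cite{Zhang} obtained $\psi(N)\ll N/\log N$. Recently Han and Zhong \cite{HZ} proved
$$N^{1/10000}\ll\psi(N)\ll N^{64/65}\,.$$
They report \cite[Remark 1.2]{HZ} that a longer version of their argument gives the exponents $1/117$ and $5/8$. We bring the upper bound down to the size of random fluctuations.

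\begin{theorem}\label{t:main}
For every $\eps>0$ and all sufficiently large $N$ there is a set $A$ of $N$ positive integers, all less than $\exp(N^\eps)$, such that
$$\sfr(A)\le N/3+N^{1/2+\eps}\,.$$
\end{theorem}

Reduction modulo a prime $p>\exp(N^\eps)$ gives subsets of $\mathbb F_p^*$ with the same property. In the last section we explain in what sense the exponent $1/2$ is a barrier.

Our set has two parts. The smaller part is a union of dilates of sparse random sets. It acts as a test: a sum--free set $S$ loses there an amount proportional to its distance from the nearest $B_x$ (Section \ref{s:test}). The larger part is sampled from a distribution which gives no $B_x$ much more than a third of the mass (Section \ref{s:bohr}), and it is arranged in long chains $a,2a,4a,\dots$ An element of $S$ slightly outside $B_x$ excludes its double, which lies inside $B_x$. Thus $S$ can gain on $B_x$ only at the ends of the chains, and this lets a small test control a much larger set (Section \ref{s:final}). Where the test fails badly we fall back on a weaker construction (Section \ref{s:weak}).

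Several ingredients come from earlier work. Putting weight on small, highly divisible integers is the strategy of \cite{EGM}, and averaging over multiplicative F{\o}lner sets is due to Eberhard \cite{Eberhard}. The Fourier expansion with the character modulo $3$ is used as in \cite{Bourgain,SS}. Step 2 in the proof of Proposition \ref{p:test} is a sparse version of \cite[Proposition 4.1]{HZ}, see also \cite{Zhang}. Han and Zhong also use containers, and progressions with a random difference chosen to produce cancellation in the character. Step 1 is in the spirit of \cite{BMS1}.

\section{Definitions and preliminaries}

We write $[L]=\{1,\dots,\lfloor L\rfloor\}$, $\T=\R/\Z$, $e(t)=e^{2\pi it}$ and $S/u=\{a\in\N:ua\in S\}$. The distance from $t$ to $\Z$ is $\|t\|$, and $\chi$ is the non--principal character modulo $3$. Logarithms are natural. For a multiset $A$ put
$$\ex(S,A)=|S\cap A|-|A|/3\,,$$
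where both terms are counted with multiplicity.

We measure how close $x$ is to a rational with small denominator by
$$\D_L(x)=\max\Big(L^{-1/2},\ \max_{q\ge1}\frac1{q(1+L\|qx\|)}\Big)\,.$$
There is always a reduced fraction $b/q$ such that
\begin{equation}\label{f:approx}
q\le L^{1/2},\qquad |qx-b|\le L^{-1/2},\qquad \frac1{q(1+L|qx-b|)}\le\D_L(x)\,,
\end{equation}
with equality in the last inequality if $\D_L(x)>L^{-1/2}$. In that case take the maximizing $q$, and otherwise use Dirichlet's theorem. For $a\in\N$ and $L'\le L$ the definition gives
\begin{equation}\label{f:dil}
\D_{L'}(ax)\le \frac{aL}{L'}\,\D_L(x)\,,\qquad\text{and}\qquad \D_{L'}(ax)\ge\D_L(x)\ \text{ if } aL'\le L\,.
\end{equation}
If $\|x-y\|\le t/L$, then $1/\D_L(y)\le1/\D_L(x)+t/\D_L(x)^2$, whence
\begin{equation}\label{f:pert}
\D_L(x)\le2\D_L(y)+\sqrt{2t\D_L(y)}\,.
\end{equation}

\begin{lemma}\label{l:disc}
Let $b/q$ be reduced and $\delta=|qx-b|$. For any interval $P$ of at most $\ell$ integers and any arc $I\subseteq\T$,
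$$|\{a\in P:ax\in I\}|=|P||I|+O\Big(\frac{\ell}{q(1+\ell\delta)}+\ell\delta+q\Big)\,.$$
In particular, the error is always $O(\ell\D_\ell(x))$.
\end{lemma}
\begin{proof}
The function $\varphi(y)=|\{j \bmod q:y+j/q\in I\}|-q|I|$ has period $1/q$, mean zero and variation $O(1)$ on a period. Cut $P$ into blocks of $q$ consecutive integers. For the first elements $a$ of the blocks, the points $ax$ advance in steps of length $\delta$. Comparing with an integral, we see that the sum of $\varphi$ over these points is $O(\min(\ell/q,1/(q\delta))+1+\ell\delta)$. The points of each block lie within $\delta$ of the corresponding translate of $q^{-1}\Z$. It remains to apply this to $I$ enlarged and shrunk by $\delta$. The last claim follows from \eqref{f:approx}.
\end{proof}

\begin{lemma}\label{l:freq}
Let $\beta>0$ be sufficiently small. If $\D_\ell(x),\D_\ell(y)\le\beta$ and $|[\ell]\cap B_x\setminus B_y|\le\beta\ell$, then $\min_\pm\|x\pm y\|\ll\beta/\ell$.
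\end{lemma}
\begin{proof}
By Lemma \ref{l:disc}, the sets $B_x$ and $B_y$ differ in $O(\beta\ell)$ elements of $[\ell]$. Let $\phi$ be the indicator of $(1/3,2/3)$, so that $\widehat\phi(j)=-\sqrt3\chi(j)/(2\pi j)$ for $j\ne0$. Take any sequence of examples with $\beta\to0$ and correlate both sets with $e(ax)$. Along a subsequence we get
$$\widehat\phi(1)=\sum_j\widehat\phi(j)\lim\E_{a\in[\ell]}\,e(a(jy-x))\,.$$
A limit can be non--zero only if $\ell\|jy-x\|$ is bounded. Since $\D_\ell(x),\D_\ell(y)\to0$, this happens for at most one $j$, and $j\ne0$. Hence $j=\pm1$ and the limit equals $1$.

So for small $\beta$ we may assume, after changing signs, that $y=x+t/\ell$ with $0\le t\le1/10$. Every $a\in[\ell/2,\ell]$ with $ax\in(2/3-t/2,2/3)$ lies in $B_x\setminus B_y$. Lemma \ref{l:disc} now gives $t\ll\beta$.
\end{proof}

We use two known results. The first is Kneser's inequality with its equality case. It follows from \cite[Corollary 1.2, Theorem 1.5]{Tao}, applied to the supports, by letting the error tend to zero as in \cite[Section 3]{Tao}.

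\begin{lemma}\label{l:kneser}
Let $\mathbf H$ be a compact connected abelian group. Let $f_1,f_2,f_3:\mathbf H\to[0,1]$ have positive means and satisfy $f_1(h)f_2(h')f_3(-h-h')=0$ almost everywhere. Then the sum of the means is at most $1$. If all three means equal $1/3$, then there are a non--zero character $\gamma:\mathbf H\to\T$ and $\theta_i\in\T$ with $\theta_1+\theta_2+\theta_3=0$ such that $f_i$ is almost everywhere the indicator of $\{\|\gamma+\theta_i\|>1/3\}$.
\end{lemma}

The second is the container theorem \cite{BMS2}, \cite[Corollary 3.6]{ST} for the hypergraph of solutions to $a+b=c$, whose codegrees are bounded.

\begin{lemma}\label{l:cont}
For every $\delta>0$ and every finite $\Gamma\subset\N$ there is a family of at most $\exp(O_\delta(|\Gamma|^{1/2}\log|\Gamma|))$ subsets of $\Gamma$, each with at most $\delta|\Gamma|^2$ solutions to $a+b=c$, such that every sum--free subset of $\Gamma$ is contained in one of them.
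\end{lemma}

\section{The case of random subsets of an interval}\label{s:test}

Let $L$ be a large integer and let $L^{1/2}\log^2L\le n\le2L^{2/3}$. Put
$$s_0=\frac{L\log^3L}{n^2}\,,\qquad R=\Big\lceil\frac{L\log L}n\Big\rceil,\qquad \nu(a)=\frac{2n}{3L}\Big(2-\frac aL\Big)\,.$$
Then $s_0\ge L^{-1/3}$ and $R+\sqrt{n\log L}=o(s_0n)$. An {\it $(L,n)$--test} is a random set $U\subseteq[L]$ which contains each $a$ independently with probability $\nu(a)$.

Call a set {\it simple} if it has the form $\{a\in P:ax\in I,\ ay\in I'\}$, where $P\subseteq[L]$ is an interval and each of $I,I'$ is a union of at most two arcs. A simple set is determined by a cell in an arrangement of $O(L^2)$ hyperplanes in bounded dimension, so there are $L^{O(1)}$ simple sets. We write $\nu(Q)=\sum_{a\in Q}\nu(a)$.

\begin{lemma}\label{l:typ}
With probability $1-o(1)$ the following hold for all sum--free $S\subseteq\N$.

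{\rm(P1)} For every simple $Q$ we have $|U\cap Q|=\nu(Q)+o(s_0n)$.

{\rm(P2)} If $\Gamma$ is simple and $|\Gamma|\ge s_0L$, then there is a set $T$ with $S\cap\Gamma\subseteq T\subseteq\Gamma$ which has $o(|\Gamma|^2)$ solutions to $a+b=c$ and satisfies $|U\cap T\cap Q|=\nu(T\cap Q)+o(n|\Gamma|/L)$ for all simple $Q$.

{\rm(P3)} Let $Q$ be simple and let $Z\subseteq S\cap[L]$, $|Z|=R$. Consider either the pairs $(a,b)\in Q^2$ with $b-a\in Z$, or those with $a\ne b$ and $a+b\in Z$. Put $\mu=R^{-1}\sum\min(\nu(a),\nu(b))$, summed over these pairs. If $\mu\ge s_0n$, then $|U\cap Q\setminus S|\ge(1/2-o(1))\mu$.
\end{lemma}
\begin{proof}
Chernoff's bound gives (P1). Together with Lemma \ref{l:cont} it gives (P2), because $|\Gamma|^{1/2}\log L=o(n|\Gamma|/L)$.

For (P3) fix $Q$ and $Z$. The pairs form a bipartite graph between two copies of $Q$, with degrees at most $R$. Give each edge with both ends in $U$ the weight $1/(R\max(\nu(a),\nu(b)))$. The expected total weight is $\mu$. Given that an edge is present, the total weight at either end has mean at most $1+o(1)$ and variance $o(1)$, since $R\nu(a)\gg\log L$. Deleting the edges at overloaded vertices and rescaling, we get a fractional matching of expected size $(1-o(1))\mu$. So the largest matching has expected size at least $(1-o(1))\mu$.

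This size changes by at most $2$ when one element of $U$ is changed, and a matching of size $k$ is certified by $2k$ elements. By Talagrand's inequality \cite[Section 7.7]{AS}, the size is below $(1-\delta)\mu$ with probability at most $e^{-c(\delta)\mu}$. There are $L^{R+O(1)}$ graphs and $\mu\gg R\log^2L$, so the union bound applies. Finally, every edge has an end outside $S$, and every integer is used at most twice in a matching.
\end{proof}

We call $U$ {\it typical} if (P1)--(P3) hold. The essential feature of the next result is that the loss in \eqref{f:T3} is linear in $s$, down to the scale $s_0$.

\begin{proposition}\label{p:test}
There are absolute constants $0<c<1$ and $C>2$, and for every $\eta>0$ there is an integer $q_0$, with the following property. Let $L$ be large, let $U$ be a typical $(L,n)$--test and let $S\subseteq\N$ be sum--free. Then one of the following holds.

{\rm(I)} The set $S$ contains fewer than $R$ multiples of $q_0$ in $[L/q_0]$.

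{\rm(II)} There are $x$ and $s$ with $\D_L(x)\le\eta$ and $\D_L(x)+s_0\le s\le1$ such that
\begin{gather}
|U\cap B_x\setminus S|\le sn\,,\label{f:T1}\\
|\{z\in S\cap[L]:\|zx\|<1/3-s\}|<R\,,\label{f:T2}\\
\ex(S,U)\le(-cs+C\D_L(x)+Cs_0)\,n\,.\label{f:T3}
\end{gather}
Moreover, $s\le1/10$ unless $\D_L(x)\le s_0$.
\end{proposition}
\begin{proof}
Put $s(x)=|U\cap B_x\setminus S|/n+\D_L(x)+s_0$.

\smallskip
{\it Step 1. There is an absolute constant $C_0\ge1$ such that \eqref{f:T2} holds for every $x$ with $s=C_0s(x)$.}

Suppose that $Z$ consists of $R$ elements counted in \eqref{f:T2}. For $z\in Z$, the conditions $a\in B_x$ and $a-z\in B_x$ say that $ax$ lies in an arc of length $1/3-\|zx\|>s$. For large $C_0$, Lemma \ref{l:disc} gives at least $sL/2$ such $a\in[L]$ with $a\ne z/2$. The numbers $a$ and $|a-z|$ lie in $Q=B_x\cap[L]$ and have sum or difference $z$. So one of the two families in (P3) has $\mu\ge sn/6$. This gives $s(x)\ge s/13$, which is false for $C_0>13$.

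\smallskip
{\it Step 2. For every $\eta_0>0$ there is $k$ such that, if $L\ge k$, {\rm(I)} fails for $q_0=k!$, and $\ex(S,U)\ge-n/k$, then $\inf_xs(x)\le\eta_0$.}

Suppose there is a counterexample for each $k$. All limits are taken along a fixed non--principal ultrafilter. Let $T$ be given by (P2) for $\Gamma=[L]$. Extend $1_T$ and $1_{S\cap U}/\nu$ to even functions on $\Z/4L\Z$, supported on $[-L,L]$.

In the ultraproduct of the dual groups, let $\Sigma$ be the subgroup generated by $\iota:a\mapsto a/4L$ and by all characters at which the normalized Fourier coefficients of $1_T$ have a non--zero limit. By Parseval's identity $\Sigma$ is countable. Let $\mathbf G$ be its compact dual group, and put $t=4\iota:\mathbf G\to[-2,2)$.

By (P2) we have $\sum_{a\in T\cap U}e(a\xi)/\nu(a)=\sum_{a\in T}e(a\xi)+o(L)$ for all $\xi$. Testing against non--negative trigonometric polynomials, we see that the limits of the Fourier coefficients of $1_{S\cap U}/\nu$ and $1_T$ on $\Sigma$ are the Fourier coefficients of even functions $0\le F\le F_T\le1$ on $\mathbf G$. These functions vanish for $|t|>1$. Coefficients of modulus less than $\delta$ contribute at most $\delta$ to $\sum\widehat{1_T}^3=o(1)$, so $\sum\widehat{F_T}^3=0$. Therefore $F(u_1)F(u_2)F(u_3)=0$ for almost all triples with $u_1+u_2+u_3=0$. Call such a triple {\it admissible} if all $|t(u_i)|\le1$.

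Let $\mathbf H$ be the identity component of $\ker\iota$, and let $\overline F$ be the average of $F$ over cosets of $\mathbf H$. We claim that $\overline F\le1/2$ almost everywhere. Otherwise $\int(F-1/2)\varphi>0$ for some non--negative trigonometric polynomial $\varphi$ on $\mathbf G/\mathbf H$. A character is trivial on $\mathbf H$ exactly when some positive multiple of it lies in $\Z\iota$. So, for a fixed $q$, the polynomial $\varphi$ is a Lipschitz function of $a/L$ on every residue class modulo $q$. Hence there is $c'>0$ such that for every small fixed $\lambda>0$ some progression $Q\subseteq[L]$ of difference $q$ and diameter $\asymp\lambda L$ has
$$|S\cap U\cap Q|\ge(1/2+c')\nu(Q)\,.$$
Since (I) fails, $S$ contains $R$ multiples of $q$ of size $o(L)$. Now (P3) applies with $\mu=(1-O(\lambda))\nu(Q)$ and contradicts (P1).

It follows that $\sum_i\overline F(u_i)\le1$ for almost all admissible triples. Indeed, this is Lemma \ref{l:kneser} if the three terms are positive, and it follows from the claim otherwise. For a random admissible triple, $t(u_i)$ has density $(2-|t|)/3$. So the mean of $\overline F(u_i)$ is $\lim|S\cap U|/n\ge1/3$, and equality holds almost everywhere. Averaging over translations by $\ker\iota$ shows that $\overline F$ depends only on $t$. Then $\overline F-1/3$ is an even measurable solution of Cauchy's equation, so $\overline F=1/3$ on $|t|\le1$.

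We may now apply the equality case of Lemma \ref{l:kneser}. The character in that lemma is determined up to sign by each $f_i$, so it is the same for almost all cosets. Extending it to $\gamma\in\Sigma$, we find that on $|t|\le1$ the function $F$ is the indicator of $\{\|\gamma+\theta\|>1/3\}$. Here $\theta$ is measurable and $\mathbf H$--invariant, it is odd because $F$ is even, and $\sum_i\theta(u_i)=0$ on admissible triples.

Expand $e(\theta)$ in a Fourier series on cosets of $\ker\iota$. For an admissible triple, the three coefficient sequences have $\ell^2$--norm $1$ and their termwise product has sum $1$. So they are supported on one common character, which is then the same for almost all cosets. After subtracting an extension of this character, $\theta$ becomes an odd measurable solution of Cauchy's equation in $t$. Thus on $|t|\le1$ the function $F$ is the indicator of
$$\{\|\gamma'+\kappa t\|>1/3\}\,,$$
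where $\kappa\in\R$ and $\gamma'=(\gamma_k')\in\Sigma$ is non--trivial on $\mathbf H$.

Put $x=\gamma'_k+\kappa/L$. No positive multiple of $\gamma'$ lies in $\Z\iota$, so $\D_L(x)\to0$. The displayed set has null boundary, so $|S\cap U\cap B_x|/n\to1/3$. Hence $s(x)\to0$, a contradiction.

\smallskip
{\it Step 3. If $s(x)\le2\inf_ys(y)$ and $s=C_0s(x)$ is less than a small absolute constant, then \eqref{f:T3} holds.}

Otherwise there are examples with $L\to\infty$ and $s\to0$ which violate \eqref{f:T3} for $c=1/k$ and $C=k$. Step 1 gives $\ex(S,U)\le O(sn)$. Therefore
\begin{equation}\label{f:near}
\D_L(x)+s_0=o(s)\,,\qquad |U\cap B_x|-|S\cap U|\le o(sn)\,.
\end{equation}
We magnify the boundary of $B_x$. Let $\Gamma$ be the set of $a\in[-L,L]$ such that $ax\equiv1/3+\sigma s$ modulo $1$ with $-1\le\sigma\le2$, and give $a$ the coordinates $(t,\sigma)=(a/L,\sigma)$. By Lemma \ref{l:disc} these points are equidistributed in $[-1,1]\times[-1,2]$, with density $sL$. The map $a\mapsto|a|$ identifies $\Gamma$ with a simple set, to which we apply (P2).

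Pass to a subsequence along which the relative density of $T$ converges weakly to a function $F(t,\sigma)\in[0,1]$. Put $F=0$ for $\sigma<-1$ and $F=1$ for $\sigma>2$. We claim that
\begin{equation}\label{f:pair}
F(u_3)\big(F(u_1)+F(u_2)-1\big)\le0
\end{equation}
for almost all $u_i\in[-1,1]\times\R$ with $u_1+u_2+u_3=0$. If some $\sigma_i$ is outside $[-1,2]$, then some $\sigma_j<-1$ and \eqref{f:pair} is trivial. Inside the rectangle, sum the inequality
$$1_T(a_3)\big(1_T(a_1)+1_T(a_2)-1\big)\le1_T(a_1)1_T(a_2)1_T(a_3)$$
over $a_1+a_2+a_3=0$ against a non--negative continuous function of the coordinates. The right--hand side gives $o(s^2L^2)$. Each term on the left involves at most two of the variables, which range freely, so it passes to the weak limit. This proves \eqref{f:pair}.

Put
$$h(t)=\int\big(1_{\sigma>0}-F(t,\sigma)\big)\,d\sigma\,,\qquad g(t)=\operatorname{ess\,inf}\{\sigma:F(t,\sigma)>0\}\,.$$
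Then $h(t)\ge g(t)$, with equality only if $F(t,\cdot)$ is the indicator of a half--line. Integrating \eqref{f:pair} in $\sigma_1$ and letting $\sigma_3$ tend to $g(t_3)$, we get $h(t_1)+h(t_2)\ge-g(t_3)$. So for almost all $t_1+t_2+t_3=0$,
\begin{equation}\label{f:hhh}
h(t_1)+h(t_2)+h(t_3)\ge h(t_3)-g(t_3)\ge0\,.
\end{equation}
In particular $\int_{-1}^1(2-|t|)h(t)\,dt\ge0$. On the other hand, by Step 1 and (P2), the difference $|U\cap B_x|-|S\cap U|$ is at least
$$|U\cap B_x\setminus(\Gamma\cup S)|+|U\cap T\setminus S|+\frac{2sn}3\int_{-1}^1(2-|t|)h(t)\,dt-o(sn)\,.$$
By \eqref{f:near} the first two terms are $o(sn)$ and the integral vanishes. So equality holds throughout \eqref{f:hhh}. Consequently $h(t)=g(t)=\kappa t$ for some $|\kappa|\le1$, and $F$ is the indicator of $\{\sigma>\kappa t\}$.

For $x'=x-\kappa s/L$ the set $B_{x'}$ corresponds exactly to this half--plane. Hence $|U\cap B_{x'}\setminus S|=o(sn)$ by (P1) and (P2). Also $\D_L(x')=o(s)$ by \eqref{f:pert}. Thus $s(x')=o(s(x))$, contrary to the choice of $x$.

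\smallskip
To finish, fix a small absolute $\eta_0$, take $k$ from Step 2 and put $q_0=k!\,\lceil10/\eta\rceil!$. If $\ex(S,U)<-n/k$, then (II) holds with $x=\sqrt2$ and $s=1$, provided $c\le1/k$. Otherwise, if (I) fails, the three steps give $x$ and $s\le1/10$ satisfying \eqref{f:T1}--\eqref{f:T3}. If $\D_L(x)>\eta$, then $\|zx\|\le1/10$ for all multiples $z$ of $q_0$ in $[L/q_0]$, and \eqref{f:T2} implies (I). So $\D_L(x)\le\eta$.
\end{proof}

\section{A set with a subpolynomial saving}\label{s:weak}

Put $\eps_L=\exp(-\log L/(\log\log L)^7)$. We first construct a highly divisible random integer.

\begin{lemma}\label{l:div}
Fix $A>0$. For large $L$ there is a random $z\in[L]$ such that $\Pr(z=a)\le L^{-1+o(1)}$ for all $a$, and for all $x$ and $0\le s\le1/10$,
$$\Pr(\|zx\|\ge1/3-s)\le1/3+2s-\min(A\D_L(x),1/5)+\eps_L\,.$$
\end{lemma}
\begin{proof}
Let $\Lambda=\log L/(\log\log L)^3$, $P=e^{\Lambda/\log\Lambda}$ and $Y=e^{\Lambda\log^2\Lambda}=L^{o(1)}$. For primes $p\le P$ put
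$$b_p=\min\Big(p\log\Lambda,\frac\Lambda{\log p}\Big)\ge\log\Lambda\,,\qquad \pi_p=\frac{1+b_p}{p+b_p}\,,$$
and take independent $v_p$ with $\Pr(v_p\ge k)=\pi_p^k$. Let $v_\infty$ be an independent copy of $v_2$. We treat $\infty$ as a second copy of the prime $2$. Summing a geometric series gives
\begin{equation}\label{f:loc}
\E\,p^{-(k-v_p)_+}\le\pi_p^k(1+1/b_p)\,.
\end{equation}
Let $d=\prod_{p\le P}p^{v_p}$ and $\mathfrak d=2^{v_\infty}d$. Since $\E\log\mathfrak d\ll\Lambda\log\Lambda$, we have $\mathfrak d\le Y/P$ with probability $1-o(1)$. To define $z$, condition on $\mathfrak d\le Y$ and put $z=di$ with $i$ uniform in $[L/\mathfrak d]$. The bound for $\Pr(z=a)$ is clear.

Take $b/q$ from \eqref{f:approx}, and let $k\ge0$ be minimal with $2^k\ge10L|x-b/q|$. Put
$$\mathfrak q=2^kq\,,\qquad \mathfrak n=2^{(k-v_\infty)_+}\,q/(q,d)\,.$$
Then $\D_L(x)\le20/\mathfrak q+L^{-1/2}$. If $\mathfrak n=1$, then $\|zx\|\le1/10$. In general, by Lemma \ref{l:disc}, the probability that $\|zx\|\ge1/3-s$ given $d$ and $v_\infty$ is $1/3+2s+O(1/\mathfrak n+YL^{-1/2})$. So, up to a normalizing factor $1+o(1)$, it remains to bound
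\begin{equation}\label{f:lossy}
O\big(\E[1_{\mathfrak n>1}/\mathfrak n]\big)-\tfrac13\Pr(\mathfrak n=1,\ \mathfrak d\le Y)\,,
\end{equation}
where the variables are unconditioned.

Suppose that $\mathfrak q\le P$, and put $\pi=\Pr(\mathfrak n=1)$. We have
$$\sum_{p\mid\mathfrak q}\frac1{b_p}\ll\frac{\log\log\Lambda}{\log\Lambda}+\frac{\log\mathfrak q}\Lambda=o(1)\,,$$
so the first term in \eqref{f:lossy} is $o(\pi)$ by \eqref{f:loc}. Geometric variables have no memory, so $\Pr(\mathfrak n=1,\mathfrak d\le Y)=\pi\,\Pr(\mathfrak d\le Y/\mathfrak q)$. Thus \eqref{f:lossy} is at most $-\pi/4$. Since $p\pi_p\ge\max(3/2,\min(p,b_p)/2)$, we have $\mathfrak q\pi\ge80A$ unless $\mathfrak q=O_A(1)$, in which case $\pi=1-o(1)$. Either way the required bound follows.

Suppose that $\mathfrak q>P$. Then $A\D_L(x)=o(\eps_L)$. For an absolute $c'>0$, the quantity $\pi_p(1+1/b_p)$ is at most $1-c'/\log\Lambda$ for $3\le p\le\Lambda^2$, and it is at most $p^{-1/3}$ for $p>\Lambda^2$. Also $\pi_2\le1-c'/\log\Lambda$, and primes $p>P$ do not divide $d$. Hence \eqref{f:loc} gives $\E[1/\mathfrak n]\ll\mathfrak q^{-c'/(2\log^2\Lambda)}=o(\eps_L)$.
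\end{proof}

\begin{proposition}\label{p:weak}
For large $L$ there is a non--empty $G\subseteq[L]$ with $\psi(G)\ll\eps_L|G|$ such that no ratio of two distinct elements of $G$ is a power of $2$.
\end{proposition}
\begin{proof}
Put $k=\lceil70/c\rceil$, $A=kC$ and $\eta=1/(5A)$, and take $q_0$ from Proposition \ref{p:test}. Let $L_i=\lfloor L/q_0^{2i}\rfloor$ and $n=\lfloor L_k^{2/3}\rfloor$. Take independent $(L_i,n)$--tests $U_i$ for $0\le i<k$, and a multiset $V$ of $10n$ independent samples from Lemma \ref{l:div} with parameter $L_k$. Consider the multiset
$$G'=U_0\cup q_0U_1\cup\dots\cup q_0^{k-1}U_{k-1}\cup q_0^kV\,.$$
With positive probability all $U_i$ are typical, $V$ meets every simple set in the expected number of terms up to $O(\sqrt{n\log L})$, and at most $nL^{-1/3+o(1)}$ pairs of terms of $G'$ have ratio $2^j$ with $j\ge0$. We obtain $G$ by deleting these pairs. It suffices to prove $\ex(S,G')\le O(\eps_Ln)$ for every sum--free $S$.

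Apply Proposition \ref{p:test} to each pair $S/q_0^i$, $U_i$. Suppose that (I) holds for some $i$, and take the first such $i$. Each earlier test has excess at most $(C\eta+o(1))n$, while $S$ contains only $o(n)$ terms of the later tests and of $q_0^kV$. So
$$\ex(S,G')\le(kC\eta+1-10/3+o(1))n<0\,.$$
Otherwise we have $x_i$, $s_i$ and $\D_i=\D_{L_i}(x_i)\le\eta$ for every $i$. By \eqref{f:T2}, \eqref{f:dil} and Lemma \ref{l:div} at the point $q_0^{k-i}x_i$,
$$\ex(S,q_0^kV)\le10n\,(7s_i-A\D_i+O(\eps_L))\,.$$
This is trivially true if $s_i>1/10$, as then $\D_i=o(\eps_L)$. Average over $i$ and add the inequalities \eqref{f:T3}. The coefficients of all $s_i$ and $\D_i$ become non--positive, and the result follows.
\end{proof}

\section{The case of the sets $B_x$}\label{s:bohr}

From now on $\eps>0$ is small and fixed, and $D$ is a large integer. Implied constants may depend on $\eps$, except that the constant in $D^{O(\eps)}$ is absolute. Put
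$$\LL=\log D\,,\quad r=\lceil30\LL^{1-\eps/2}\rceil\,,\quad K=\exp(\LL^{1-\eps/3})\,,\quad M=2^{\lceil D^\eps\rceil}\,.$$
Then $\LL^{O(r)}=K^{o(1)}$ and $K=D^{o(1)}$. Fix distinct {\it auxiliary} primes $p_1,\dots,p_r\in[\LL^3,2\LL^3]$, and let $\FF$ be the set of products $\prod p_i^{a_i}$ with $0\le a_i\le\LL^6$.

In the next proposition, $\DD(x)$ is a measure of discrepancy. The point is that any discrepancy makes the mass of $B_x$ smaller than $1/3$.

\begin{proposition}\label{p:bohr}
Let $D^{2+\eps/2}\le H\le D^3$ and $E=D^{2+10\eps}/H$. There are a random pair $(f,m)\in\FF\times[H]$ and a function $\DD\ge0$ such that, for all $x\in M^{-1}\Z$, $0<s\le1/10$, $0<t\le1$ and $q,a\in\N$,
\begin{gather}
\Pr(fm\in B_x)\le1/3-\DD(x)/K+E\,,\label{f:Ba}\\
\Pr(1/3-s\le\|fmx\|\le1/3)\ll s+\DD(x)+E\,,\label{f:Bb}\\
\D_H(x)\le K\DD(x)+E\,,\label{f:Bc}\\
\Pr(f=1,\ q\mid m,\ m\le tH)\ge t/(Kq)-E\,,\label{f:Bd}\\
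\Pr(m=a)\le D^{10\eps}/H\,.\label{f:Be}
\end{gather}
\end{proposition}

The integer $m$ will lie in a progression with a random difference $d\le D^2$, which we now define. Let $y=\exp(\LL^{\eps/2})$, and put $\beta_p=\min(p,\LL)^{-\eps}$ for $p\le y$. Let $d_0$ be a product of powers of the primes $p\le y$, with independent exponents and $\Pr(p^k\mid d_0)=(p\beta_p)^{-k}$. Let $d_1$ be uniform among the multiples of $d_0$ in $[D]$, with $d_1=1$ if $d_0>D$. Let $d_2$ be independent and uniform in $[D]$. Define $d$ by removing all auxiliary primes from $d_1d_2$.

We compare $d$ with $d^*=d_0z_1z_2$, where $z_1,z_2$ are independent uniform profinite integers. The valuations $v_p$ of $d^*$ are independent. Put $\pi(e)=\Pr(e\mid d^*)$.

\begin{lemma}\label{l:d}
For all $e$ we have $\Pr(e\mid d)\le D^{3\eps}/e$. If $e\le D^{1-\eps}$ has no auxiliary prime factor, then
$$(1-\delta)\pi(e)\le\Pr(e\mid d)\le\pi(e)\,,$$
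where $\delta=\delta(D)$ satisfies $r^{-1}\log(1/\delta)\to\infty$.
\end{lemma}
\begin{proof}
Put $e'=e/(e,d_0)$ and $\kappa=\log\log\LL/\log y$. Given $d_0$, the probability that $e\mid d_1$ lies between $(1-(2e'd_0/D)^\kappa)/e'$ and $1/e'$. Since the exponents of $d_0$ have no memory, a computation at each prime gives
$$\E\big[(e'd_0/e)^\kappa/e'\big]\le\E[1/e']\cdot\E d_0^\kappa\,.$$
Here $\E[1/e']=\Pr(e\mid d_0z_1)$ and $\E d_0^\kappa\le\exp(O(\LL^\eps\log^2\LL))$. For $e\le D^{1-\eps}$ we have $(e/D)^\kappa\le\exp(-\eps\LL^{1-\eps/2}\log\log\LL)$. This gives the required comparison between $d_1$ and $d_0z_1$.

Next, $\Pr(e\mid d_1d_2)$ lies between $1-e/D$ and $1$ times
$$\E(e,d_1)/e=e^{-1}\sum_{j\mid e}\varphi(j)\Pr(j\mid d_1)\,,$$
where $\varphi$ is Euler's function. The same expression with $d_0z_1$ in place of $d_1$ equals $\pi(e)$. This proves the second claim, and shows that $\Pr(e\mid d)\le\pi(e)$ for all $e$. Finally, $d\le D^2$, and $\pi(e)\le e^{\eps-1+o(1)}$ by the divisor bound.
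\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bohr}]
Let $W(t)=e^{-\pi t^2}$. Independently of $d$ and of each other, take $\xi>0$ with density $2W$, a uniform $u\in[1/D,1]$, and exponential variables $\tau_1,\dots,\tau_r$ with mean $\LL^4$. Put
$$f=\prod_ip_i^{\lfloor\tau_i/\log p_i\rfloor},\quad v=\frac{e^{\tau_1+\dots+\tau_r}}f\,,\quad h=\frac{uH}K\,,\quad \ell=\frac{hv}d\,,\quad m=d\lceil\xi\ell\rceil\,.$$
Then $1\le v\le K^{o(1)}$, $\Pr(f=1)=K^{-o(1)}$ and $\E[1/h]\ll K\LL/H$. The event $(f,m)\notin\FF\times[H]$ has probability at most $D^{-10}$. We work with the variables above, and at the end replace the pair by $(1,1)$ on this event.

Given $d,h,v$, each value of $m$ has probability at most $2d/h$. Summing over $d\mid a$ and using Lemma \ref{l:d}, we get \eqref{f:Be}. In \eqref{f:Bd} we may assume that $t/(Kq)>E$. The event
\begin{equation}\label{f:event}
f=1\,,\qquad t/2\le u\le t
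\end{equation}
has probability $tK^{-o(1)}$. On this event $\ell\ge2q$ and $d\ell\le tH$. With probability $\gg1/q$ the integer $\lceil\xi\ell\rceil$ is then a multiple of $q$ not exceeding $\ell$. This proves \eqref{f:Bd}.

\smallskip
{\it Expansion over rationals.} Let $0<\alpha<1/2$ be at distance at least $1/(3M)$ from $M^{-1}\Z$, and fix all variables except $\xi$. Up to $O(1/\ell)$ in total variation, $\lceil\xi\ell\rceil$ is distributed as $|i|$, where $i\in\Z$ has weight $W(i/\ell)/\ell$. Truncate the Fourier series of $1_{\|\cdot\|>\alpha}$ at frequency $M^2$, and use Poisson's formula
$$\frac1\ell\sum_iW(i/\ell)\cos(2\pi kifdx)=\sum_bW(\ell(kfdx-b))\,.$$
Write $b/k=fd\rho$ with $\rho\in\mathbb Q$. Let $n$ be the denominator of $fd\rho$, so that $k=nj$, and put $Z_\rho=hvfn(x-\rho)$. We obtain
\begin{equation}\label{f:exp}
\Pr_\xi(\|fmx\|>\alpha)=1-2\alpha-\sum_\rho\frac1n\sum_{j\le M^2/n}\frac{2\sin(2\pi nj\alpha)}{\pi j}W(jZ_\rho)+O\Big(\frac1\ell+\frac1M\Big).
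\end{equation}
By partial summation the inner sum is $O(W(Z_\rho))$. For $\alpha=1/3$ it equals $\chi(n)\Psi(Z_\rho)+O(nM^{-2}W(Z_\rho))$, where
$$\Psi(t)=\frac{\sqrt3}\pi\sum_{j\ge1}\frac{\chi(j)}jW(jt)\,,\qquad \tfrac14W\le\Psi\le W\,.$$
The last inequalities hold because the series is alternating.

Write the denominator of $\rho$ as $qf_0$, where $f_0$ is composed of auxiliary primes and $q$ is coprime to them. Let $\RR$ be the set of $\rho$ with $q\le D^{1-\eps}$ and $f_0\le M$. We show that the other $\rho$ contribute $o(E)$ to the expectation of \eqref{f:exp}. Fractions with denominators in $[X,2X]$ are $1/(4X^2)$--separated. So for all real $\theta$ and all $\lambda>0$,
\begin{equation}\label{f:space}
\sum_{X\le n\le2X}\ \sum_{(b,n)=1}\frac1nW(\lambda(n\theta-b))\ll\frac1X+\frac1\lambda\,.
\end{equation}
It follows that the sum of the absolute values of all terms is $O(D^2)$, so the event $f\notin\FF$ is negligible. It also follows that the terms with $n>D$ contribute $O((1/D+1/\ell)\log M)$, which has expectation $o(E)$.

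If $f\in\FF$, $n\le D$ and $\rho\notin\RR$, then $f\rho=b'/q'$ in lowest terms, with $D^{1-\eps}<q'\le D^3$. Considering the possible values $e=(q',d)$, we get from Lemma \ref{l:d}
$$\E_d\frac{W(Z_\rho)}n\le\sum_{e\mid q'}\Pr(e\mid d)\,\frac e{q'}\,W\Big(\frac{h(q'fx-b')}{D^2}\Big)\le\frac{D^{4\eps}}{q'}W\Big(\frac{h(q'fx-b')}{D^2}\Big)\,.$$
By \eqref{f:space} these terms also have total expectation $o(E)$.

Define
$$\DD(x)=\sum_{\rho\in\RR}\E\frac{W(Z_\rho)}n\,.$$
Comparing \eqref{f:exp} at $\alpha=1/3$ and at a value just below $1/3-s$ gives \eqref{f:Bb}. In \eqref{f:Bc} we may assume that $\D_H(x)>E$. Then $\D_H(x)=t/q$ with $t=1/(1+H|qx-b|)$ for some $\rho=b/q\in\RR$. On the event \eqref{f:event} we have $n\le q$ and $|Z_\rho|\le1$, which gives \eqref{f:Bc}. Since $e^{O(r)}=K^{o(1)}$, the remaining estimate \eqref{f:Ba} will follow from
\begin{equation}\label{f:pos}
\E\frac{\chi(n)}n\Psi(Z_\rho)\ge e^{-O(r)}\,\E\frac{W(Z_\rho)}n\qquad(\rho\in\RR)\,.
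\end{equation}

\smallskip
{\it Positivity.} Fix $\rho\in\RR$ and $h$. We have $n=n_0n_1\cdots n_r$, where $n_0=q/(q,d)$ and $n_i$ is a power of $p_i$ depending only on $\tau_i$. Let $\sigma_0$ be the law of $\log n_0$, weighted by $\chi(n_0)/n_0$. For $i\ge1$ let $\sigma_i$ be the law of $\tau_i+\log n_i$, weighted by $\chi(n_i)/n_i$. With $\sigma=\sigma_1*\dots*\sigma_r$, the left--hand side of \eqref{f:pos} equals
\begin{equation}\label{f:int}
\int\Psi(he^t(x-\rho))\,d(\sigma_0*\sigma)(t)\,.
\end{equation}
The measure $\sigma_0$ is signed. We shall split it into $r$ factors and smooth each of them with one $\sigma_i$.

Let $p_i^k\,\|\,f_0$ and $t_i=k\log p_i$. If $\tau_i\ge t_i$, then $n_i=1$. For $1\le j\le k$, the interval on which $n_i=p_i^j$ is moved onto $[t_i,t_i+\log p_i)$ with weight $\pm p_i^{-j}$. So $\sigma_i$ is supported on $[t_i,\infty)$, where it has density
\begin{equation}\label{f:dens}
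(1+O(\LL^{-3}))\,\LL^{-4}\exp(-t/\LL^4)\,.
\end{equation}
The same is true if $\chi$ is replaced by $1$.

Define $\sigma_0^*$ like $\sigma_0$, with $d^*$ in place of $d$. Then $\sigma_0^*/\pi(q)$ is the convolution, over $p^k\,\|\,q$, of the measures with mass $\chi(p)^jc_{p,j}$ at $j\log p$ for $0\le j\le k$, where
$$c_{p,0}=1\,,\qquad c_{p,j}=\frac{\Pr(v_p=k-j)}{p^j\,\pi(p^k)}\quad(j\ge1)\,.$$
For $p\le y$, the factor $d_0$ ensures that $\Pr(v_p=i)\le p\beta_p\Pr(v_p=i+1)$ for all $i$. For $p>y$ we have $\Pr(v_p=i)=(i+1)(1-1/p)^2p^{-i}$, and we put $\beta_p=k/(k+1)$. In both cases $c_{p,j+1}\le\beta_pc_{p,j}$. The number $q$ has at most $\LL^{1-\eps/2}$ prime factors greater than $y$, counted with multiplicity, and $\sum_{p\mid q,\,p\le y}\beta_p\ll\LL^{1-\eps}$. Consequently
\begin{equation}\label{f:beta}
\sum_{p\mid q}\beta_p\le2\LL^{1-\eps/2},\qquad \prod_{p\mid q}(1-\beta_p)\ge e^{-O(r)},\qquad \sum_{e\mid q}\frac eq\,\pi(e)\le e^{O(r)}\pi(q)\,.
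\end{equation}
In the last sum, the factor at $p$ is at most $\pi(p^k)/(1-\beta_p)$.

Divide the primes $p\mid q$ into $r$ groups, some possibly empty, so that each group is a single prime or has $\sum\beta_p\le1/4$. This is possible by \eqref{f:beta}. Accordingly $\sigma_0^*=\pi(q)\,\gamma_1*\dots*\gamma_r$. Each $\gamma_i$ is supported on $[0,\LL]$ and has total variation $O(\LL)$. For every $w\ge0$ we have $\gamma_i([0,w])\ge1-\beta_p\gg1/\LL$ if the group is a single prime, because the $c_{p,j}$ decrease. For the other groups $\gamma_i([0,w])\ge2-\prod(1-\beta_p)^{-1}\ge2/3$. By \eqref{f:dens}, the density of $\gamma_i*\sigma_i$ with respect to $\sigma_i$ at $t\ge t_i$ is $\gamma_i([0,t-t_i])+O(\LL^{-2})$. Convolving over $i$, we conclude that
\begin{equation}\label{f:meas}
\sigma_0^**\sigma\ge e^{-O(r)}\pi(q)\,\sigma\,.
\end{equation}

Put $T=\pi(q)\int W(he^t(x-\rho))\,d\sigma(t)$. By M\"obius inversion, Lemma \ref{l:d} and \eqref{f:beta}, the total variation of $\sigma_0-\sigma_0^*$ is at most
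$$\delta\sum_{e\mid e'\mid q}\frac eq\,\pi(e')\le\delta e^{O(r)}\pi(q)\,.$$
This measure is supported on $[0,\infty)$, and $W$ decreases on $[0,\infty)$. Hence \eqref{f:meas} shows that \eqref{f:int} is at least $(e^{-O(r)}-\delta e^{O(r)})T\ge e^{-O(r)}T$. In the same way,
$$\E\frac{W(Z_\rho)}n\le2^r\,\E[1/n_0]\,\frac T{\pi(q)}\le e^{O(r)}T\,.$$
This proves \eqref{f:pos}.
\end{proof}

\section{The case of arbitrary sum--free sets}\label{s:final}

We write $\EE$ for any error term of size at most $D^{1+O(\eps)}$.

\begin{theorem}\label{t:D}
There is a set $A\subseteq[\exp(D^{o(1)})]$ with $D^2\le|A|\le D^{2+o(1)}$ and $\psi(A)\le D^{1+O(\eps)}$.
\end{theorem}
\begin{proof}
{\it The construction.} Put $J=K^8$, $J'=\lceil J\LL^2\rceil$ and $w_j=J^{-1}(1-1/J)^j$. All sums over $j$ below run over $0\le j\le J'$. For $u=2^{a}\prod p_i^{a_i}$ define
$$\omega(u)=\exp\Big(-\frac a{2J'}-\frac{a_1+\dots+a_r}{r\LL^6}\Big)\,.$$
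Call $u$ a {\it node} if $\omega(u)\ge D^{-1+2\eps}$. There are $D^{o(1)}$ nodes, they are at most $\exp(D^{o(1)})$, and divisors of nodes are nodes. On the set
$$\PP=\{2^if:\ f\in\FF,\ 0\le i\le2J'\}$$
we have $\omega\ge e^{-2}$. For a node $u$ put
$$L_u=\lceil\omega(u)D^3\rceil\,,\qquad N_u=\omega(u)D^2\,,\qquad n_u=\sum_{j:\,2^j\mid u}w_jN_{u/2^j}\,.$$
Then $N_u/J\le n_u\le2N_u$ and $n_{uu'}\ge\omega(u')n_u$. By Proposition \ref{p:weak} we can fix $G\subseteq[D^\eps]$ with $\psi(G)\le K^{-30}|G|$ and with no ratio of distinct elements equal to a power of $2$.

For every node $u$ take an $(L_u,n_u)$--test $U_u$. Its parameters are in the range of Section \ref{s:test}, and $R\le s_0n_u\le\EE$.

For every node $g$ take $\lceil K^6N_g/(J|G|)\rceil$ samples $(f,m,k)$. Here $(f,m)$ comes from Proposition \ref{p:bohr} with $H=H_g=L_g/(100D^\eps)$, and $k\ge0$ is independent of it, with $\Pr(k=i)=w_i$. Thus $\Pr(k\ge i)=Jw_i$. Let $A_g$ be the multiset union, over the samples, of the sets
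\begin{equation}\label{f:cluster}
\{g\,2^if\gamma m:\ \gamma\in G,\ 0\le i\le k\}\,.
\end{equation}
All choices are independent. Note that $\gamma m\le L_u/10$ for all nodes $u\in g\PP$, and that $K^6N_gE\le\EE$.

Let $A'$ be the multiset union of all $uU_u$ and all $A_g$, and let $A$ be its underlying set. With probability $1-o(1)$ the following three statements hold, and we fix such an outcome.

(a) All tests are typical, and $k\le J'$ in every sample.

(b) Consider an event $\{k=j\}$ or $\{k\ge j\}$, intersected either with $\{fmx\in I\}$ for an arc $I$ and $x\in M^{-1}\Z$, or with $\{f=1,\ q\mid m,\ m\le tH_g\}$. For every $g$, the number of samples in each such event is within $\EE$ of its expectation. This follows from Hoeffding's inequality, since there are $M^{O(1)}$ events.

(c) At most $\EE$ pairs of terms of $A'$ are equal. Indeed, the terms within one test or one set \eqref{f:cluster} are distinct. By \eqref{f:Be} the expected multiplicity of every integer in $A'$ is at most $D^{-1+O(\eps)}$, and $\E|A'|\le D^{2+o(1)}$. So Markov's inequality applies.

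The set $A$ has the required size. By (c) it suffices to show that $\ex(S,A')\le\EE$ for every sum--free $S\subseteq\N$.

\smallskip
{\it Reduction to one node.} Apply Proposition \ref{p:test}, with $\eta=1$, to $S/u$ and $U_u$. In case (II) we get $x_u$, $s_u$ and $\D_u=\D_{L_u}(x_u)$. Otherwise (I) holds, and we put $s_u=\D_u=1$. In both cases
\begin{equation}\label{f:U}
\ex(S,uU_u)\le n_u(-cs_u+C\D_u)+\EE\,.
\end{equation}
Call $uz\in S$ {\it exceptional} if $z$ is counted in \eqref{f:T2} or in (I), respectively. By (c), at most $\EE$ terms of $A'$ are exceptional. If $u$ is not a node, put $s_u=\D_u=0$. Let $J_0=\lceil\LL^2\rceil$ and
$$t_u=\max\{s_{2^ifu}:\ f\in\FF,\ 0\le i\le J_0\}\,.$$
We claim that for every node $g$,
\begin{equation}\label{f:claim}
\ex(S,A_g)\le N_g\sum_jw_j\Big(-C\D_{2^jg}+O\Big(\frac{t_{2^jg}}{K^2}\Big)\Big)+\frac{N_g}{K^{20}}\sum_{u\in g\PP}s_u+\EE\,.
\end{equation}
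Assume this, and add \eqref{f:U} and \eqref{f:claim} over all nodes. By the definition of $n_u$, the terms with $\D_u$ cancel. Furthermore,
$$\sum_un_ut_u\le K^{o(1)}\sum_un_us_u\,,\qquad \sum_gN_g\sum_{u\in g\PP}s_u\ll J|\PP|\sum_un_us_u\,,$$
and $J|\PP|=K^{16+o(1)}$. Therefore
$$\ex(S,A')\le(-c+o(1))\sum_un_us_u+\EE\le\EE\,,$$
as required.

It remains to prove \eqref{f:claim}. If some element of $g\PP$ is not a node, then $N_g+|A_g|\le\EE$ and the claim is trivial. So assume that $g\PP$ consists of nodes.

\smallskip
{\it Case 1: $s_u>1/K$ for some $u\in g\PP$.}

The multiset $A_g$ is a union of dilates $g2^jfmG$, each of excess at most $K^{-30}|G|$. Their total excess is at most $K^{-24}N_g+\EE$, which is covered by the last two terms of \eqref{f:claim}. We show that many of these dilates essentially miss $S$.

Fix $j$ and put $u=2^jg$. Suppose first that $u$ is in case (II) with $s_u\le1/10$ and $\D_u>L_u^{-1/2}$. Write $\D_u=t/q$ with $t=1/(1+L_u\|qx_u\|)$. If $f=1$, $q\mid m$ and $m\le tH_g$, then $\|\gamma mx_u\|\le1/10$ for all $\gamma\in G$. So the dilate $umG$ meets $S$ only in exceptional elements. In case (I) the same conclusion holds with $q=q_0$ and $t=1/q_0$. In the remaining cases $\D_u\le s_0$, so $K^6N_g\D_u\le\EE$.

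Such a dilate has excess $-|G|/3$, apart from exceptional terms. By \eqref{f:Bd} and (b), these dilates contribute in total at most
$$-K^6N_g\sum_jw_j\frac{\D_{2^jg}}{3q_0^2K}+\EE\,.$$
This proves \eqref{f:claim} in Case 1.

\smallskip
{\it Case 2: $s_u\le1/K$ for all $u\in g\PP$.}

All nodes in $g\PP$ are now in case (II). We first show that their frequencies are consistent. Let $p\in\{2,p_1,\dots,p_r\}$, let $u,pu\in g\PP$, and put $\ell=\lfloor L_{pu}/p\rfloor$. Consider
$$Q=\{a\in[\ell]:\ \|ax_{pu}\|>1/3,\ \|apx_u\|<1/3-s_u\}\,.$$
If $a\in Q\cap U_{pu}$ and $pua\notin S$, then $a$ is counted in \eqref{f:T1} for $pu$. If $pua\in S$, then $pa$ is counted in \eqref{f:T2} for $u$. So (P1) gives $|Q|\ll(s_u+s_{pu})L_g$. By Lemma \ref{l:disc} the same bound holds for $|[\ell]\cap B_{x_{pu}}\setminus B_{px_u}|$. In view of \eqref{f:dil}, Lemma \ref{l:freq} applies with $\beta\asymp p^2(s_u+s_{pu})=o(1)$. It gives
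\begin{equation}\label{f:cons}
\min_\pm\|x_{pu}\pm px_u\|\ll p^3(s_u+s_{pu})/L_g\,.
\end{equation}

Next we use the shadowing property of the doubling map to find a single $x$ such that
\begin{equation}\label{f:shadow}
\min_\pm\|2^jfx\pm x_{2^jfg}\|\ll t_{2^jg}/L_g\qquad(f\in\FF,\ j\le J')\,.
\end{equation}
We prove this for $j\le2J'-(\Omega(f)+1)J_0$ by induction on the number $\Omega(f)$ of prime factors of $f$. This range includes all $j\le J'$. Note that each $x_u$ may be replaced by $-x_u$, and that $2^{-J_0}\le t_u/L_g$.

For $f=1$, choose the signs successively so that the least residues $\delta_i$ of $x_{2^{i+1}g}-2x_{2^ig}$ modulo $1$ obey \eqref{f:cons}. Put $x=x_g+\sum_{i<2J'}2^{-i-1}\delta_i$. Then $2^jx-x_{2^jg}\equiv\sum_{i\ge j}2^{j-i-1}\delta_i$, which gives \eqref{f:shadow}.

Now pass from $f$ to $f'=pf$. By the induction hypothesis and \eqref{f:cons}, we can choose the signs so that the least residues $y_i$ of $x_{2^if'g}-2^if'x$ are $o(1/L_g)$ for $j\le i\le j+J_0$. Let $u=2^if'g$ with $j\le i<j+J_0$. Then $\|x_{2u}-2x_u\|=o(1/L_g)$. If also $\|x_{2u}+2x_u\|\le1/L_g$, then $\|4x_u\|\le2/L_g$ and $\D_u\gg1$, whereas $\D_u\le s_u\le1/K$. So \eqref{f:cons} holds for $u$ and $2u$ with the minus sign, and $|y_{i+1}-2y_i|\ll t_{2^jg}/L_g$. Hence
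$$|y_j|\le\sum_{j\le i<j+J_0}2^{j-i-1}|y_{i+1}-2y_i|+2^{-J_0}\ll t_{2^jg}/L_g\,.$$
The implied constant here is absolute, so it does not grow during the induction. This proves \eqref{f:shadow}. Since $\log(2^jf)\le D^{o(1)}$, we may round $x$ to a point of $M^{-1}\Z$.

By \eqref{f:T2} and \eqref{f:shadow}, every non--exceptional term $ga\in S$ of $A_g$, with $a=2^jf\gamma m$, satisfies
$$\|ax\|\ge1/3-O(t_{2^jg})>1/6\,.$$
If $a\notin B_x$, then $1/6<\|ax\|<1/3$, because $M$ is a power of $2$. Hence $2a\in B_x$, while $2ga\notin S$ because $S$ is sum--free. If $j<k$, then $2ga$ is the next term of the same chain in \eqref{f:cluster}. So the number of terms of $A_g$ in $S$ is at most the number of terms in $gB_x$, plus the number of exceptional terms, plus the number of terms with $j=k$ and $1/3-O(t_{2^jg})\le\|ax\|\le1/3$.

Recall that $\Pr(k=j)=\Pr(k\ge j)/J$. By (b), \eqref{f:Ba} and \eqref{f:Bb}, we obtain
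$$\ex(S,A_g)\le K^6N_g\sum_jw_j\,\E_{\gamma\in G}\Big(-\frac{\DD(2^j\gamma x)}K+O\Big(\frac{t_{2^jg}+\DD(2^j\gamma x)}{K^8}\Big)\Big)+\EE\,.$$
Let $u=2^jg$. By \eqref{f:Bc} and \eqref{f:dil} we have $K\DD(2^j\gamma x)\ge\D_{L_u}(2^jx)-E$. Therefore
$$\ex(S,A_g)\le N_g\sum_jw_j\Big(-\frac{K^4}2\D_{L_u}(2^jx)+O\Big(\frac{t_u}{K^2}\Big)\Big)+\EE\,.$$
Finally, \eqref{f:pert} and \eqref{f:shadow} give $\D_u\le K^3\D_{L_u}(2^jx)+t_u/K^2$. Since $K\ge2C$, this implies \eqref{f:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The function $\psi$ is invariant under dilations and subadditive on disjoint unions. Apply Theorem \ref{t:D} with $D=\lfloor N^{1/(2+\eps)}\rfloor$. A union of at most $N^\eps$ disjoint dilates of the resulting set has between $N/2$ and $N$ elements. Repeat this for the remainder $O(\log N)$ times, and fill a bounded final remainder with arbitrary new elements. Disjointness is ensured by dilating each set by one more than the largest element used so far. We get $N$ integers below $\exp(N^{O(\eps)})$ with $\psi\le N^{1/2+O(\eps)}$. It remains to rescale $\eps$.
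\end{proof}

\section{Concluding remarks}

Independent sampling cannot give an exponent below $1/2$. Let $A$ consist of a fixed set together with further integers, chosen independently with probabilities at most $1/2$ whose sum is $n\ge1$. The function $F(x)=\ex(B_x,A)$ has mean zero on $\T$, so $\psi(A)\ge\frac12\|F\|_1$. For each $x$ the random variable $F(x)$ has variance $\asymp n$ and fourth central moment $O(n^2)$. Hence
$$\E\,\psi(A)\gg\sqrt n\,.$$

More generally, Bourgain \cite{Bourgain} proved that
$$\psi(A)\gg\frac1{\log|A|}\int_0^1\Big|\sum_{a\in A}\cos(2\pi ax)\Big|\,dx\,.$$
A power improvement of Theorem \ref{t:main} would therefore require sets for which this integral is at most $|A|^{1/2-\delta}$ for some fixed $\delta>0$. We conjecture that $\psi(N)=N^{1/2+o(1)}$, but we do not prove the matching lower bound for arbitrary sets.

\end{document}
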